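# Wave front sets and the Sobolev gap of a Harish-Chandra module

Claude

*Autonomous unpublished manuscript*

### Contents

Introduction

I. Wave front set of a sequence of vectors
- I.1. Frequency cut-offs
- I.2. Symbolic calculus at high frequency
- I.3. The wave front set and its location

II. Propagation towards low frequencies
- II.1. Contracting the nilpotent cone
- II.2. Descent
- II.3. A uniform Casselman–Wallach theorem

III. The gap of a unitary representation
- III.1. The upper bound
- III.2. Random vectors
- III.3. The value of the gap

Appendix: an elliptic estimate with parameter

References

**Résumé :** Nous montrons que l'écart de Sobolev d'un module de Harish-Chandra est majoré indépendamment du module. Nous le calculons pour toute représentation tempérée irréductible d'un groupe semi-simple, et nous déterminons son maximum sur le dual unitaire.

**Abstract:** The Sobolev gap is the number of derivatives lost in the Casselman–Wallach theorem. We prove that, for a given real reductive group and a given weight, it is bounded independently of the Harish-Chandra module. For a semisimple group we compute it for every irreducible tempered representation and find its maximum over the unitary dual. The proof cuts a vector into pieces with small wave front sets and moves each piece to a lower frequency by the coadjoint action.

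**Mathematics Subject Classification:** 22E46, 22E30, 35A27

## Introduction

This article applies the microlocal analysis of vectors developed by D. Manchon [M] to the comparison of norms on a representation. Refining a notion of R. Howe [Hw], Manchon attaches to a distribution vector a wave front set in $\mathfrak g^*$ by means of the operators
$$a^{W,\pi}=\int_{\mathfrak g}\mathcal F^{-1}a(x)\,\pi(\exp x)\,dx .$$
We need two features of his construction. These operators cut a vector into pieces with small wave front sets, and the group moves those sets by the coadjoint action.

Let $V$ be a Harish-Chandra module for a real reductive group $G$. For a norm $p$ on $V$ put $p_s(v)=p\big((1+\Delta_K)^{s/2}v\big)$, where $\Delta_K$ is the Laplacian of a maximal compact subgroup. The Casselman–Wallach theorem [Ca], [W], in the form given to it in [BK], says that any two $G$-continuous norms satisfy $q\le Cp_s$ for some $s$.

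Fix a weight $w$ bounding the growth of the representations. Bernstein, Ganguly, Krötz, Kuit and Sayag [BGKKS] measure the loss by the *Sobolev gap*
$$s(V,w)=\inf\{s\ge0:\ q\lesssim p_s\ \text{ for all $w$-bounded norms } p,q\}.\tag{$*$}$$
(They use the smallest and the largest such norm, which comes to the same.) They show that $s(V,1)=1$ for the non-trivial irreducible unitary representations of $SL(2,\mathbb R)$. For general $G$ they obtain uniform bounds in two families, the discrete series and the minimal principal series. Uniform finiteness in general is left open. To our knowledge the gap has not been determined on the tempered dual of any group of higher rank.

We settle the question of uniform finiteness:

**Theorem II.3.1** (first part). *There are a compact set $\Omega\subset G$ and a constant $c$, depending only on $G$, such that for every weight $w$ and every Harish-Chandra module $V$ having a $w$-bounded norm,*
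$$s(V,w)\le c+3\log_2\sup_\Omega w .$$

The multiplicative constant is uniform as well. If $V$ has infinitesimal character $\lambda$, it is enough to compare $p$ and $q$ on the $K$-types of size $O(1+|\lambda|)$. The proof does not use the Casselman–Wallach theorem.

For unitary representations the method gives exact values. For a nilpotent element $\xi$ put
$$\delta(\xi)=\tfrac12\big(\operatorname{rk}(\operatorname{ad}\xi)+\operatorname{rk}(\operatorname{ad}\xi)^3+\operatorname{rk}(\operatorname{ad}\xi)^5+\cdots\big).\tag{$**$}$$
For irreducible $V$, let $\mathcal O_V$ be the complex nilpotent orbit attached to the annihilator of $V$, and let $\delta(V)$ be the value of $\delta$ on it. The first term of $(**)$ is the Gelfand–Kirillov dimension $d(V)$.

**Theorem III.3.1.** *Let $G$ be connected semisimple with finite centre, and let $V$ be irreducible and unitary. Then*
$$d(V)\le s(V,1)\le\delta(V).$$
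*Moreover $s(V,1)=\delta(V)$ if $V$ is tempered, or if $(\operatorname{ad}\xi)^3=0$ on $\mathcal O_V$.*

It follows that the maximum of the gap over the unitary dual is the sum of the heights of the positive restricted roots, counted with multiplicity (Corollary III.3.4). For $SL(n,\mathbb R)$ this is $n(n^2-1)/6$. For non-tempered $V$ with $(\operatorname{ad}\xi)^3\neq0$ we obtain only the two bounds.

Part I adapts Manchon's calculus to sequences of vectors in Banach representations. For unitary representations, a much more precise rescaled calculus is due to P. Nelson and A. Venkatesh [NV].

Part II contains the main argument. A vector of high frequency is microlocalized on the nilpotent cone, and every nilpotent direction is contracted by some element of $G$. So the vector is almost a sum of boundedly many translates of vectors of half the frequency, and we iterate. The scheme resembles the Lasota–Yorke inequalities for transfer operators.

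Part III counts the translates sharply and proves the lower bounds. Counting $K$-types to find a Sobolev exponent goes back to J. Bernstein and A. Reznikov [BR].

**Notation:**

(0.1). $G$ is a real reductive group in Harish-Chandra's class, with Cartan decomposition $\mathfrak g=\mathfrak k\oplus\mathfrak p$ and Iwasawa decomposition $KAN$. The half-sum of the positive restricted roots, with multiplicities, is $\rho$. We identify $\mathfrak g^*$ with $\mathfrak g$ by an invariant form which is negative on $\mathfrak k$ and positive on $\mathfrak p$. The associated Euclidean norm is $|\xi|$, and $B(t)$ is the open ball of radius $t$.

(0.2). For an orthonormal basis $(X_j)$ adapted to $\mathfrak k\oplus\mathfrak p$, put $\Delta=-\sum X_j^2$ and $\Delta_K=-\sum_{X_j\in\mathfrak k}X_j^2$. Let $z_1,\dots,z_r$ be the symmetrizations of homogeneous generators of $S(\mathfrak g)^G$, of degrees $d_i>0$. We include the Casimir element $z_1=2\Delta_K-\Delta$. The common zero set of their symbols is the nilpotent cone $\mathcal N\subset\mathfrak g$.

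(0.3). On a Harish-Chandra module $V$ put $\Lambda=(1+\Delta_K)^{1/2}$. The sum $V_R$ of its eigenspaces with eigenvalue $\le R$ is finite-dimensional, and $\mathfrak gV_R\subset V_{R+c}$ with $c=c(G)$.

A norm $p$ on $V$ is *$G$-continuous* if its completion $E_p$ is a continuous representation $\pi$ of $G$ with underlying $(\mathfrak g,K)$-module $V$. By Harish-Chandra's analyticity theorem, the $K$-finite matrix coefficients of $E_p$ depend only on $V$.

(0.4). A *weight* is a locally bounded function $w:G\to(0,\infty)$ with $w(gg')\le w(g)w(g')$. A $G$-continuous norm is *$w$-bounded* if $p(\pi(g)v)\le Cw(g)p(v)$. It is *normalized* if one can take $C=1$. Every $w$-bounded norm is equivalent to a normalized one, namely $\sup_g p(\pi(g)v)/w(g)$.

(0.5). A *regular pair* $(V,p)$ is a Harish-Chandra module with a normalized norm for which every $\pi(z_i)$ is bounded. Its *size* is
$$\nu=1+\max_i\|\pi(z_i)\|^{1/d_i}.$$
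If $V$ has infinitesimal character $\lambda$, every normalized norm gives a regular pair, and $\nu\le C(1+|\lambda|)$.

(0.6). In Parts I and II, constants $C$ may depend on $G$ and $w$, but not on the module or on the normalized norms. Constants implicit in $\lesssim$, and constants in Part III, may depend on these too.

## I. Wave front set of a sequence of vectors

### I.1. Frequency cut-offs

We use the following consequence of the $L^1$-boundedness of Riesz means on a compact Lie group [Cl]. There is an integer $l$ such that, for $\psi\in C_c^\infty(-20,20)$ and $R\ge\frac12$, the convolution kernel of $\psi(\Lambda^2/R^2)$ on $K$ has $L^1$-norm at most $C\|\psi\|_{C^l}$.

Fix $\chi\in C_c^\infty(-4,4)$ equal to $1$ on $[-1,1]$, and put $P_R=\chi(\Lambda^2/R^2)$. This operator is the identity on $V_R$ and maps $E_p$ into $V_{2R}$. Note that $P_{1/2}=0$.

**Lemma I.1.1.** *Let $p$ be normalized. For $R\ge\frac12$, $s\ge0$ and $m\in\mathbb N$:*

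1) *$p(P_Rv)\le Cp(v)$ for $v\in E_p$, and $P_Rv\to v$ as $R\to\infty$.*

2) *$p\big((P_{2R}-P_R)v\big)\le C(1+s)^lR^{-s}p(\Lambda^sv)$ for $v\in V$. When $s$ is an even integer this holds for all smooth $v$.*

3) *$p(\Lambda^{2m}v)\le C(1+m)^l(2R)^{2m}p(v)$ for $v\in V_R$.*

*Proof.* Apply the kernel bound to $\chi(y)$, to $(\chi(y/4)-\chi(y))y^{-s/2}1_{y>0}$, and to $y^m\chi(y)$. The convergence in 1) follows from the density of $V$. •

**Lemma I.1.2.** *Let $(V,p)$ be a regular pair and let $R\ge\nu$. For $u\in U(\mathfrak g)$ of order $m$ and $v\in V_R$,*
$$p(\pi(u)v)\le C_uR^mp(v).$$

*Proof.* Since $\Delta=2\Delta_K-z_1$, we have $p(\pi(\Delta)v)\le CR^2p(v)$. Lemma A.1 then gives the case $m=1$. Iterate, using $\mathfrak gV_R\subset V_{R+c}$. •

### I.2. Symbolic calculus at high frequency

A *high-frequency sequence* consists of regular pairs $(V^n,p^n)$, of sizes $\nu_n$, and of numbers $R_n$ with $R_n/\nu_n\to\infty$. We fix one, and omit the index $n$ from $V,p,\pi,R$.

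A sequence of smooth vectors $v_n\in E_p$ is *tame* if $R^{-m}p(\pi(u)v_n)$ is bounded for every $m\geq 0$ and every $u$ of order $m$. By Lemma I.1.2, bounded sequences $v_n\in V_{tR}$ are tame for any fixed $t>0$.

Choose a free ultrafilter on $\mathbb N$ and put $|v|=\lim p(v_n)$ along it. Bounded sequences, modulo those with $|v|=0$, form a Banach space. It is a Hilbert space if the $E_p$ are. Let $\mathcal T$ be the image of the tame sequences. The group $G$ acts on it termwise. For $x\in\mathfrak g$ we also put
$$U(x)v=\big(\pi(\exp(x/R))\,v_n\big)_n .$$
Fix $\kappa\in C_c^\infty(\mathfrak g)$, equal to $1$ near $0$ and supported in an exponential chart. Let $w_0$ be the supremum of $w$ on $\exp(\operatorname{supp}\kappa)$.

**Lemma I.2.1.** *$U$ is a strongly continuous representation of the additive group $\mathfrak g$ on $\overline{\mathcal T}$, bounded by $w_0$. On $\mathcal T$ its derivative in the direction $X$ is given termwise by $R^{-1}\pi(X)$.*

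*Proof.* The bound is clear, and $U(x)$ preserves tame sequences. For such a sequence, Taylor's formula gives
$$p\big(\pi(\exp(x/R))v_n-v_n-R^{-1}\pi(x)v_n\big)=O(|x|^2),\qquad |x|\le1,$$
uniformly in $n$. This proves continuity and the formula for the derivative.

For fixed $x,y$ we have $\exp(x/R)\exp(y/R)=\exp((x+y)/R)\exp(x'/R)$ with $x'=O(1/R)$. The last factor acts trivially in the limit. •

In particular, for $u$ of order $m$ the operator $R^{-m}\pi(u)$ is well defined on $\mathcal T$. It depends only on the principal symbol $\sigma_u$, which we normalize by $\sigma_X(\xi)=i\langle\xi,X\rangle$.

Write a Schwartz function on $\mathfrak g^*$ as $a(\xi)=\int\check a(x)e^{i\langle\xi,x\rangle}dx$, and put
$$\operatorname{Op}(a)=\int_{\mathfrak g}\check a(x)\,U(x)\,dx .$$
On a tame sequence this is given termwise by
$$\int_{\mathfrak g}\kappa(x/R)\,\check a(x)\,\pi(\exp(x/R))\,dx,$$
because the Riemann sums converge uniformly in $n$. Up to a sign convention, this is Manchon's operator for the symbol $a(\cdot/R)$, with its kernel cut off by $\kappa$. The kernels are bounded in $L^1$ and supported in a fixed compact set, so $\operatorname{Op}(a)$ preserves $\mathcal T$.

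**Proposition I.2.2.** *On $\mathcal T$ we have:*

1) *$\operatorname{Op}(ab)=\operatorname{Op}(a)\operatorname{Op}(b)$ and $\|\operatorname{Op}(a)\|\le w_0\|\check a\|_{L^1}$.*

2) *$\operatorname{Op}(a)\,R^{-m}\pi(u)=\operatorname{Op}(a\sigma_u)$ for $u$ of order $m$.*

3) *$\pi(g)\operatorname{Op}(a)\pi(g)^{-1}=\operatorname{Op}(a\circ\operatorname{Ad}g^{-1})$.*

4) *If the representations are unitary and $\sum|a_i|^2\le1$, then $\sum|\operatorname{Op}(a_i)v|^2\le|v|^2$.*

*Proof.* By Lemma I.2.1, assertions 1) and 2) are the usual rules for the Fourier transform. Assertion 3) follows from $\pi(g)U(x)\pi(g)^{-1}=U(\operatorname{Ad}(g)x)$. Assertion 4) is the spectral theorem for the unitary representation $U$. •

### I.3. The wave front set and its location

Following [M, § II.3], we define for $v\in\mathcal T$
$$WF(v)=\bigcap_{\operatorname{Op}(a)v=0}a^{-1}(0).$$
This closed set is also the Arveson spectrum of $v$ for $U$. It is not a cone, since it records the frequency relative to $R$.

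**Proposition I.3.1.** *Let $v\in\mathcal T$ and $a\in C_c^\infty(\mathfrak g^*)$.*

1) *If $a$ vanishes near $WF(v)$, then $\operatorname{Op}(a)v=0$.*

2) *If $a=1$ near $WF(v)$, then $\operatorname{Op}(a)v=v$.*

3) *$WF(\operatorname{Op}(a)v)\subset\operatorname{supp}a$ and $WF(\pi(g)v)=\operatorname{Ad}(g)WF(v)$.*

*Proof.* For 1), compactness gives finitely many $b_j$ with $\operatorname{Op}(b_j)v=0$ and $b=\sum|b_j|^2>0$ on $\operatorname{supp}a$. Write $a=(a/b)\,b$.

For 2), take $e\in C_c^\infty$ equal to $1$ near $0$. Then $\operatorname{Op}(e(\varepsilon\,\cdot))v\to v$ as $\varepsilon\to0$. Since $WF(v)$ is compact, 1) applies to $e(\varepsilon\,\cdot)-a$ for small $\varepsilon$.

Assertion 3) follows from Proposition I.2.2. •

**Proposition I.3.2.** *Let $v\in\mathcal T$.*

1) *$WF(v)\subset\mathcal N$.*

2) *If $v_n\in V_R$ for all $n$, then $WF(v)\subset B(3)$.*

3) *If $WF(v)\subset B(t)$, then $v$ is represented by a bounded sequence of vectors of $V_{2tR}$.*

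*Proof.* 1) The norms of $R^{-d_i}\pi(z_i)$ tend to $0$. Hence $\operatorname{Op}(a\sigma_{z_i})v=0$ for every $a$.

2) The symbol of $\Lambda^2$ is $|\xi_{\mathfrak k}|^2$. Let $a\in C_c^\infty$ be supported in $\{|\xi_{\mathfrak k}|\ge t\}$, with $t>2$. Then
$$\operatorname{Op}(a)v=\operatorname{Op}\big(a\,|\xi_{\mathfrak k}|^{-2m}\big)\,R^{-2m}\Lambda^{2m}v .$$
By Lemma I.1.1 and Proposition I.2.2, the norm of this vector is at most $(2/t)^{2m}$ times a polynomial in $m$. So the vector is zero, and $|\xi_{\mathfrak k}|\le2$ on $WF(v)$. On $\mathcal N$ the symbol of $z_1$ vanishes, whence $|\xi|^2=2|\xi_{\mathfrak k}|^2\le8$.

3) Choose $t'<t$ and $a\in C_c^\infty(B(t'))$ equal to $1$ near $WF(v)$. The vector
$$R^{-2m}\Lambda^{2m}v=\operatorname{Op}\big(a|\xi_{\mathfrak k}|^{2m}\big)v$$
has norm at most $t'^{2m}$ times a polynomial in $m$. Summing Lemma I.1.1, 2) over dyadic scales gives, for $m\ge1$,
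$$p(v_n-P_{tR}v_n)\le C(1+2m)^l(tR)^{-2m}p(\Lambda^{2m}v_n).$$
Take the limit in $n$, then let $m\to\infty$. We find that $(P_{tR}v_n)$ represents $v$. •

## II. Propagation towards low frequencies

### II.1. Contracting the nilpotent cone

Let $\xi$ be nilpotent, and let $h$ be the neutral element of an $\mathfrak{sl}_2$-triple with $[h,\xi]=2\xi$. In an irreducible $\mathfrak{sl}_2$-module of dimension $k$, the positive weights are $k-1,k-3,\dots$. These are also the non-zero ranks of $\xi,\xi^3,\dots$ in that module.

Therefore $2\delta(\xi)$ is the sum of the positive eigenvalues of $\operatorname{ad}h$. Formula $(**)$ also shows that $\delta$ can only decrease in the closure of an orbit.

**Lemma II.1.1.** *Let $\delta\geq 0$ and $T\ge1$. The compact set*
$$\mathcal N_\delta=\{\xi\in\mathcal N:\ |\xi|\le3,\ \delta(\xi)\le\delta\}$$
*is covered by at most $C_GT^\delta$ sets of the form $\operatorname{Ad}(g_i)B(\frac1{2T})$, where $C_G$ depends only on $G$.*

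*Proof.* Let $0\ne\xi\in\mathcal N_\delta$. By the Jacobson–Morozov theorem there is a real neutral element for $\xi$. It is $G$-conjugate to a dominant element $h\in\mathfrak a$. Only finitely many $h$ occur, and $\rho(h)=\delta(\xi)\le\delta$.

Let $\mathfrak g_{\ge2}$ be the sum of the eigenspaces of $\operatorname{ad}h$ with eigenvalue $\ge2$. It is stable under $AN$. Hence $\xi\in\operatorname{Ad}(k)\mathfrak g_{\ge2}$ for some $k\in K$. For $T'\ge1$ put $a=\exp(\frac12(\log T')h)$. The eigenspaces of $\operatorname{ad}h$ are orthogonal, so
$$|\operatorname{Ad}(ka)^{-1}\xi|\le3/T'.$$

Let $\Omega_0$ be a compact symmetric neighbourhood of $e$. The Cartan projection of $Ka\Omega_0$ stays within a bounded distance of $\log a$. The integration formula in polar coordinates thus gives
$$\operatorname{vol}(Ka\Omega_0)\le C_Ge^{2\rho(\log a)}\le C_GT'^{\,\delta}.$$
Take a maximal family of elements $g_i\in Ka$ with disjoint sets $g_i\Omega_0$. It has $O(T'^{\,\delta})$ members, and $ka\in g_i\Omega_0^2$ for some $i$. For this $i$ we get $|\operatorname{Ad}(g_i)^{-1}\xi|\le C_G/T'$.

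Choose $T'$ to be a large constant multiple of $T$, and take the union of the families over all $h$. •

Given such a cover, choose non-negative functions $a_i\in C_c^\infty\big(\operatorname{Ad}(g_i)B(\frac1{2T})\big)$ with $\sum a_i\le1$ everywhere and $\sum a_i=1$ near $\mathcal N_\delta$. If $WF(v)\subset\mathcal N_\delta$, Proposition I.3.1 gives
$$v=\sum_i\pi(g_i)v_i,\qquad v_i=\pi(g_i)^{-1}\operatorname{Op}(a_i)v,\qquad WF(v_i)\subset B(\tfrac1{2T}).\tag{1}$$

### II.2. Descent

Let $T>1$ and $A\ge1$. A class $\mathcal C$ of regular pairs has *property $D(T,A)$* if there is a finite family $(g_i)$ for which the following holds. For every high-frequency sequence taken from $\mathcal C$ and every bounded sequence $v_n\in V_R$, one can write in $\mathcal T$
$$v=\sum\pi(g_i)v_i,\qquad WF(v_i)\subset B(\tfrac1{2T}),\qquad\sum w(g_i)|v_i|\le A|v| .$$

For two norms $p,q$ on $V$ we put
$$M(R)=\sup\{q(v):\ v\in V_R,\ p(v)\le1\}<\infty .$$

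**Proposition II.2.1.** *Suppose that $\mathcal C$ has property $D(T,A)$, and let $s>\log A/\log T$. There is a constant $C$ such that, for every $(V,p)\in\mathcal C$ and every normalized norm $q$ on $V$,*
$$q(v)\le C\,M(C\nu)\,p_s(v),\qquad v\in V.$$

*Proof.* Fix $\sigma$ with $\log A/\log T<\sigma<s$, and an integer $m>\sigma/2$. We first pass from sequences back to single vectors.

**Lemma II.2.2.** *For every $\varepsilon>0$ there is $C_\varepsilon\ge T$ with the following property. If $(V,p)\in\mathcal C$, $R\ge C_\varepsilon\nu$, $v\in V_R$ and $p(v)\le1$, then $v=\sum\pi(g_i)v_i+r$ with*
$$v_i\in V_{R/T},\qquad\sum w(g_i)p(v_i)\le A+\varepsilon,\qquad p(r)+R^{-2m}p(\Lambda^{2m}r)\le\varepsilon .$$

*Proof.* Otherwise there is a high-frequency sequence of counterexamples $v_n$. Apply $D(T,A)$ to it. By Proposition I.3.2, each $v_i$ is represented by a bounded sequence $v_{i,n}\in V_{R/T}$.

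The sequence $r_n=v_n-\sum\pi(g_i)v_{i,n}$ is tame and represents $0$. By Lemma I.2.1, $R^{-2m}\Lambda^{2m}r_n$ also represents $0$. So the required inequalities hold for some $n$, a contradiction. •

*End of the proof of Proposition II.2.1.* The remainder $r$ lies in $E_p$, where $q$ is not defined. We therefore replace $q$ by the seminorm on $E_p$
$$q_L(v)=\inf\Big\{\sum_jw(x_j)q(y_j)+L\,p\Big(v-\sum_j\pi(x_j)y_j\Big)\Big\}.$$
Here $L>0$, and the infimum is over finite families $x_j\in G$, $y_j\in V$. From the definition,
$$q_L\le Lp,\qquad q_L(\pi(g)v)\le w(g)q_L(v),\qquad q_L\le w(e)\,q\ \text{ on }V .$$

We can recover $q$ from $q_L$. Let $v\in V_R$ and write $v=\sum\pi(x_j)y_j+r$. Applying $P_R$ gives
$$v=\sum P_R\pi(x_j)y_j+P_Rr.$$
By (0.3), the vector $P_R\pi(x_j)y_j\in V$ is the same whether computed in $E_p$ or in $E_q$. Its $q$-norm is therefore at most $Cw(x_j)q(y_j)$. Also $q(P_Rr)\le CM(2R)p(r)$. Hence
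$$q(v)\le Cq_L(v)\qquad\text{for }v\in V_R,\ L\ge M(2R).\tag{2}$$

Define $M_L(R)$ like $M(R)$, with $q_L$ in place of $q$. Put $R_0=C_\varepsilon\nu$ and
$$S=\sup_{R\ge R_0/T}R^{-\sigma}M_L(R).$$
This is finite, since $M_L\le L$.

Let $R\ge R_0$, and decompose $v$ as in Lemma II.2.2. We have
$$r=P_Rr+\sum_{j\ge0}(P_{2^{j+1}R}-P_{2^jR})r$$
in $E_p$, and $q_L$ is continuous there. Lemma I.1.1 gives
$$q_L(r)\le C\varepsilon\sum_{j\ge0}2^{-2mj}M_L(2^{j+2}R)\le C'\varepsilon SR^\sigma,$$
where $C'$ is independent of $\varepsilon$ and $L$. Consequently
$$M_L(R)\le\big((A+\varepsilon)T^{-\sigma}+C'\varepsilon\big)\,SR^\sigma,\qquad R\ge R_0 .$$

Fix $\varepsilon$ so that the factor in parentheses is less than $1$. The supremum defining $S$ can then be restricted to $[R_0/T,R_0]$. Since $R_0/T\ge1$, we get $S\le w(e)M(R_0)$.

This bound does not involve $L$. By (2), and since $M$ is non-decreasing,
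$$M(R)\le CM(R_0)R^\sigma\qquad\text{for all }R\ge1.$$
Finally write $v=\sum_{j\ge-1}(P_{2^{j+1}}-P_{2^j})v$ for $v\in V$. Lemma I.1.1 gives
$$q(v)\le CM(R_0)\sum_{j\ge-1}2^{j(\sigma-s)}p_s(v),$$
and the series converges. •

### II.3. A uniform Casselman–Wallach theorem

**Theorem II.3.1.** *There are a compact set $\Omega\subset G$ and a constant $c$, depending only on $G$, with the following properties. Let $w$ be a weight, and put $s_w=c+3\log_2\sup_\Omega w$.*

1) *$s(V,w)\le s_w$ for every Harish-Chandra module $V$ having a $w$-bounded norm.*

2) *For $s>s_w$ there is $C=C(G,w,s)$ such that, if $V$ has infinitesimal character $\lambda$ and $p,q$ are normalized, then*
$$q(v)\le C\,M\big(C(1+|\lambda|)\big)\,p_s(v),\qquad v\in V .$$

*Proof.* Apply Lemma II.1.1 with $T=2$ and with $\delta$ equal to the maximum of $\delta(\xi)$ on $\mathcal N$. The $g_i$ and $a_i$ then depend only on $G$.

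By Proposition I.3.2, decomposition (1) applies to every bounded sequence $v_n\in V_R$. It satisfies
$$\sum w(g_i)|v_i|\le w_0\sum w(g_i)w(g_i^{-1})\|\check a_i\|_{L^1}\,|v| .$$
Let $\Omega$ consist of $\exp(\operatorname{supp}\kappa)$ and the $g_i^{\pm1}$, and let $2^c=1+\sum\|\check a_i\|_{L^1}$. Then the class of all regular pairs has property $D(2,2^{s_w})$. Assertion 2) follows from Proposition II.2.1 and (0.5).

For 1), let $p,q$ be $w$-bounded. We may assume $q$ normalized. Choose a finite sum of $K$-isotypic components which generates the contragredient module, and a basis $(\tilde v_j)$ of it. Put
$$p'(v)=\max_j\sup_g\frac{|\langle\pi(g)v,\tilde v_j\rangle|}{w(g)} .$$
This is a norm on $V$ with $p'\lesssim p$ and $p'(\pi(g)v)\le w(g)p'(v)$. It is therefore $G$-continuous and normalized.

The span of the $\tilde v_j$ is stable under the centre of $U(\mathfrak g)$, so the $\pi(z_i)$ are bounded for $p'$. Thus $(V,p')$ is regular. Proposition II.2.1 gives $q\lesssim p'_s\lesssim p_s$ for all $s>s_w$. •

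## III. The gap of a unitary representation

From now on $G$ is connected semisimple with finite centre, and $w=1$. The module $V$ is irreducible and unitary, with Hilbert norm $\|\cdot\|$ and completion $\mathcal H$. We write $s(V)=s(V,1)$ and $d=d(V)$, and fix a unit vector $v_0\in V$.

We shall use four known results.

(a) The principal symbols of the annihilator of $V$ have as common zero set the closure of a single complex nilpotent orbit $\mathcal O_V$ [J].

(b) One has $\dim_{\mathbb C}\mathcal O_V=2d$, and $\dim V_R\asymp R^d$ as $R\to\infty$ [V].

(c) There is a non-zero positive combination $\mu$ of invariant measures on the $G$-orbits in $\mathcal O_V\cap\mathfrak g$ such that, whenever $\check b\in C_c^\infty(\mathfrak g)$,
$$\lim_{R\to\infty}R^{-d}\operatorname{tr}\int\check b(x)\,\pi(\exp(x/R))\,dx=\int b\,d\mu .$$
The measure $\mu$ is tempered [BV], [SV].

(d) There is a finite $r_0\ge2$ such that $\|\langle v,\pi(\cdot)v_0\rangle\|_{L^{r_0}(G/\ker\pi)}\le C\|v\|$ for all $v\in\mathcal H$ [Co].

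If $p$ is a $1$-bounded norm on $V$, then so is
$$p^*(v)=\sup\{|\langle y,v\rangle|:\ y\in V,\ p(y)\le1\}.$$
Indeed, its completion is the complex conjugate of the continuous contragredient of $E_p$.

### III.1. The upper bound

**Proposition III.1.1.** *For every $1$-bounded norm $p$ and every $s>\delta(V)/2$,*
$$\|\Lambda^{-s}v\|\lesssim p(v)\lesssim\|\Lambda^sv\| .$$
*In particular $s(V)\le\delta(V)$.*

*Proof.* Let $\mathcal C$ consist of the single pair $(V,\|\cdot\|)$, and let $v_n\in V_R$ be bounded. Apply Proposition I.2.2, 2) to the annihilator of $V$. Together with (a), this shows that $WF(v)\subset\overline{\mathcal O_V}$. By Proposition I.3.2 we get $WF(v)\subset\mathcal N_{\delta(V)}$.

For any $T>1$, decomposition (1) therefore holds with $J\le C_GT^{\delta(V)}$ terms. By the Cauchy–Schwarz inequality and Proposition I.2.2, 4),
$$\sum|v_i|\le\sqrt J\,|v|.$$
So $\mathcal C$ has property $D(T,\sqrt J)$. For large $T$ we have $\log\sqrt J/\log T<s$, and Proposition II.2.1 gives the right-hand inequality.

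Applying that inequality to $p^*$ gives
$$\|\Lambda^{-s}v\|^2\le p(v)\,p^*(\Lambda^{-2s}v)\lesssim p(v)\,\|\Lambda^{-s}v\|,$$
which is the left-hand one. For two $1$-bounded norms we conclude that $q(v)\lesssim\|\Lambda^sv\|\lesssim p(\Lambda^{2s}v)$. •

*Remark:* Suppose $V$ is realized by bounded automorphic forms for a lattice $\Gamma$, for instance by cusp forms. The bounded uniformly continuous elements of $\mathcal H\subset L^2(\Gamma\backslash G)$ form a Banach representation with underlying module $V$. Hence $\|v\|_{L^\infty}\lesssim\|\Lambda^sv\|_{L^2}$ for every $s>\delta(V)/2$.

### III.2. Random vectors

A *state of frequency at most $R$* is a positive operator $\Sigma$ on $V_R$ which has trace $1$ and commutes with $K$. We extend it by zero on $V_R^\perp$ and put
$$F_\Sigma(g)=\langle\Sigma\,\pi(g)v_0,\pi(g)v_0\rangle .$$

**Proposition III.2.1.** *For every $s'>s(V)$ there is $c>0$ such that*
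$$\sup_GF_\Sigma\ge cR^{-s'}$$
*for all $R\ge1$ and all states $\Sigma$ of frequency at most $R$.*

*Proof.* Choose $s<s'$ in the set appearing in $(*)$. Choose $r>r_0$ so large that $s/(1-r_0/r)<s'$. All Lebesgue norms below are taken on $G/\ker\pi$.

By (d), the formula $p(v)=\|\langle v,\pi(\cdot)v_0\rangle\|_{r}$ defines a continuous $G$-invariant norm on $\mathcal H$. It is thus a $1$-bounded norm on $V$. We have $p^*\lesssim p_s$, and therefore
$$\|z\|^2\le C\,p(z)\,p(\Lambda^sz),\qquad z\in V.\tag{3}$$

Let $z$ be a centred complex Gaussian vector in $V_R$ with covariance $\Sigma$. Then $\mathbb E\|z\|^2=1$. The Gaussian variable $\langle z,\pi(g)v_0\rangle$ has variance $F_\Sigma(g)$. Since $\Sigma$ commutes with $\Lambda$, the variable $\langle\Lambda^sz,\pi(g)v_0\rangle$ has variance at most $R^{2s}F_\Sigma(g)$.

By Fubini's theorem,
$$\mathbb E\,p(z)^r\le C_r\int F_\Sigma^{r/2},\qquad \mathbb E\,p(\Lambda^sz)^r\le C_rR^{rs}\int F_\Sigma^{r/2}.$$
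Take expectations in (3) and use Hölder's inequality:
$$1\le CR^s\|F_\Sigma\|_{r/2}\le CR^s\,\|F_\Sigma\|_\infty^{1-r_0/r}\,\|F_\Sigma\|_{r_0/2}^{r_0/r}.$$

The function $F_\Sigma$ is a convex combination of functions $|\langle y,\pi(\cdot)v_0\rangle|^2$ with $\|y\|=1$. By (d), the last factor is bounded independently of $\Sigma$. The result follows. •

**Corollary III.2.2.** *$s(V)\ge d$.*

*Proof.* Take $\Sigma=(\dim V_R)^{-1}\mathrm{Id}_{V_R}$. Then $F_\Sigma\le(\dim V_R)^{-1}$, and we apply (b). •

### III.3. The value of the gap

**Theorem III.3.1.** *One has $d(V)\le s(V)\le\delta(V)$. Moreover $s(V)=\delta(V)$ if $V$ is tempered, or if $(\operatorname{ad}\xi)^3=0$ on $\mathcal O_V$.*

*Proof.* The inequalities are Proposition III.1.1 and Corollary III.2.2. If $(\operatorname{ad}\xi)^3=0$, then $\delta(V)=d$ by $(**)$ and (b). It remains to prove $s(V)\ge\delta(V)$ when $V$ is tempered and $\delta(V)>0$.

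Let $\Psi(g)$ be the operator norm of $g$ on the exterior algebra $\bigwedge\mathfrak g$. If $g\in KaK$ with $a$ dominant, then
$$\Psi(g)=\Psi(g^{-1})=e^{2\rho(\log a)}.$$
We shall construct a state for which $F_\Sigma$ is small everywhere. The first lemma handles large $\Psi(g)$, and the second will handle small $\Psi(g)$.

**Lemma III.3.2.** *Let $V$ be tempered. For $\varepsilon>0$, $v\in\mathcal H$ and $g\in G$,*
$$\int_K|\langle v,\pi(kg)v_0\rangle|^2dk\le C_\varepsilon\Psi(g)^{-1+\varepsilon}\|v\|^2 .$$

*Proof.* Write $[g]$ for the Dirac mass at $g$. Choose $\chi_0\in C(K)$ with $\pi(\chi_0)v_0=v_0$. For $f\in L^2(K)$ we have
$$\int_Kf(k)\pi(kg)v_0\,dk=\pi(\tau)v_0,\qquad\tau=f*[g]*\chi_0,$$
and $|\tau|\le C\,|f|*[g]*dk$.

Let $\pi_0$ be the quasi-regular representation on the flag manifold $G/MAN=K/M$, where $M$ is the centralizer of $A$ in $K$. Temperedness and Herz's majorization principle [He] give $\|\pi(\tau)\|\le\|\pi_0(|\tau|)\|$.

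The operator $\pi_0(dk)$ is the projection onto the constants. The positive function $\pi_0(g)1$ has integral $\Xi(g)$ over $K$, where $\Xi$ is Harish-Chandra's function. Young's inequality on $K$ now gives
$$\|\pi(\tau)\|\le C\|f\|_2\,\Xi(g).$$
Conclude by duality in $L^2(K)$ and Harish-Chandra's bound $\Xi^2\le C_\varepsilon\Psi^{-1+\varepsilon}$. •

**Lemma III.3.3.** *Let $u\in U(\mathfrak g)$ have order $m>0$, and suppose that $\sigma_u\mu\ne0$. There is $c>0$ such that, for arbitrarily large $R$, some unit vector $y\in V_R$ satisfies $\|\pi(u)y\|\ge cR^m$.*

*Proof.* Choose $b$ with $\check b\in C_c^\infty(\mathfrak g)$ and $\int b\sigma_u\,d\mu\ne0$. Put
$$B_R=\int\check b(x)\pi(\exp(x/R))\,dx.$$
Integration by parts in exponential coordinates gives
$$R^{-m}B_R\pi(u)=\int\beta_R(x)\,\pi(\exp(x/R))\,dx,$$
where $\beta_R\to(b\sigma_u)^\vee$ in $C_c^\infty(\mathfrak g)$. By (c) and the Banach–Steinhaus theorem, $R^{-m-d}\operatorname{tr}(B_R\pi(u))$ has a non-zero limit.

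Let $(e_j)$ be an orthonormal basis with $\Lambda e_j=\lambda_je_j$. Integration by parts also gives $\|B_R^*e_j\|\le C_k(1+\lambda_j/R)^{-k}$ for every $k$. If the lemma failed, we would have $\|\pi(u)e_j\|=o(\lambda_j^m)$. By (b) this would imply
$$|\operatorname{tr}(B_R\pi(u))|\le\sum_j\|\pi(u)e_j\|\,\|B_R^*e_j\|=o(R^{m+d}),$$
a contradiction. •

*End of the proof of the theorem.* Put $\delta=\delta(V)$, and let $D_\xi$ denote the action of $\xi\in\mathfrak g$ on $\bigwedge\mathfrak g$.

Let $\xi\in\mathcal O_V\cap\mathfrak g$, with neutral element $h$. By § II.1, the highest eigenvalue of $h$ on $\bigwedge\mathfrak g$ is $2\delta$. Hence $D_\xi^{2\delta}\ne0$. So some matrix entry $f(\xi)$ of $D_\xi^{2\delta}$ satisfies $f\mu\ne0$. This $f$ is a homogeneous polynomial of degree $2\delta$.

Fix a small $\varepsilon>0$ and an integer $n\ge\delta/(4\varepsilon)$. Let $u$ be the symmetrization of $f^n$.

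We have $D_{\operatorname{Ad}(g)\xi}=gD_\xi g^{-1}$. Thus $g$ acts with norm at most $C\Psi(g)^{2n}$ on the finite-dimensional space spanned by the products of $n$ entries of $D_\xi^{2\delta}$. Symmetrization is equivariant, so
$$\|\pi(u)^*\pi(g)v_0\|=\|\pi(\operatorname{Ad}(g^{-1})u)^*v_0\|\le C\Psi(g)^{2n}.$$

Take $R$ and $y$ from Lemma III.3.3, and put $v=\pi(u)y/\|\pi(u)y\|$. For large $R$ this is a unit vector of $V_{2R}$, and
$$|\langle v,\pi(g)v_0\rangle|\le C\big(R^{-\delta}\Psi(g)\big)^{2n}.\tag{4}$$

Let $\Sigma$ be the average of the $K$-conjugates of the projection onto $\mathbb Cv$. It is a state of frequency at most $2R$, and
$$F_\Sigma(g)=\int_K|\langle v,\pi(kg)v_0\rangle|^2dk.$$
If $\Psi(g)\le R^{\delta-\varepsilon}$, then (4) gives $F_\Sigma(g)\le CR^{-4n\varepsilon}\le CR^{-\delta}$. Otherwise Lemma III.3.2 gives $F_\Sigma(g)\le CR^{-(\delta-\varepsilon)(1-\varepsilon)}$.

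Since $R$ can be arbitrarily large, Proposition III.2.1 yields $s(V)\ge(\delta-\varepsilon)(1-\varepsilon)$. Let $\varepsilon\to0$. •

The condition $(\operatorname{ad}\xi)^3=0$ holds, for example, for minimal representations and for unitary highest weight modules.

**Corollary III.3.4.** *Let $m_\alpha$ and $\operatorname{ht}\alpha$ be the multiplicity and the height of a restricted root $\alpha$. The maximum of $s(V)$ over the unitary dual of $G$ is*
$$\sum_{\alpha>0}m_\alpha\operatorname{ht}\alpha .$$
*It is attained by the spherical unitary principal series.*

*Proof.* By (c), $\mathcal O_V$ contains a real point. Let $h\in\mathfrak a$ be the corresponding dominant neutral element. By Dynkin's theorem $\alpha(h)\in\{0,1,2\}$ for every simple restricted root. Hence $\delta(V)=\rho(h)$ is at most the stated sum, with equality when all these values are $2$.

A spherical unitary principal series representation is irreducible and tempered, and has $d=\dim N$. If $\mathfrak g_j$ denotes the $j$-eigenspace of $\operatorname{ad}h$, then
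$$2d=\dim\mathfrak g-\dim\mathfrak g_0-\dim\mathfrak g_1 .$$
So $d=\dim N$ forces $\mathfrak g_0$ to be the centralizer of $\mathfrak a$ and $\mathfrak g_1$ to vanish. Then $\alpha(h)=2$ for every simple $\alpha$, and Theorem III.3.1 applies. •

*Remark:* For $SL(2,\mathbb R)$, Theorem III.3.1 recovers the value $1$ of [BGKKS]. For the spherical unitary principal series of $SL(3,\mathbb R)$ the gap is $4$, while the Gelfand–Kirillov dimension is $3$. We do not know whether $s(V)=\delta(V)$ on the whole unitary dual. Temperedness was used only in Lemma III.3.2.

## Appendix: an elliptic estimate with parameter

The following inequality is classical [Ro]. We prove it with a parametrix depending on a parameter, as in [M, § I.2], to make clear that the constant depends only on $G$ and $w$.

**Lemma A.1.** *Let $p$ be normalized. For $R\ge1$ and every smooth vector $v\in E_p$,*
$$\max_jp(\pi(X_j)v)\le C\big(R\,p(v)+R^{-1}p(\pi(\Delta)v)\big).$$

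*Proof.* Let $e_R$ be the inverse Fourier transform of $(R^2+|\xi|^2)^{-1}$. A symbol of order $-1$ has an integrable inverse Fourier transform, as a dyadic decomposition shows. By scaling, it follows that
$$e_R,\qquad\partial_ie_R,\qquad x_k\partial_i\partial_je_R$$
all have $L^1$-norm $O(1/R)$.

Let $k_R$ be the image of the measure $\kappa e_R\,dx$ under the exponential map. In exponential coordinates, right convolution by $\Delta$ has the form
$$-\sum_j\partial_j^2+\sum_{|\alpha|\le2}b_\alpha(x)\partial^\alpha,\qquad b_\alpha(0)=0\ \text{ for }|\alpha|=2 .$$
Therefore $k_R*(R^2+\Delta)=[e]+r_R$, where $[e]$ is the Dirac mass at the identity. Both $r_R$ and $X_j*k_R$ are supported in $\exp(\operatorname{supp}\kappa)$ and have $L^1$-norm $O(1/R)$.

Apply this identity to $v$, and then apply $\pi(X_j)$:
$$\pi(X_j)v=\pi(X_j*k_R)\,\pi(R^2+\Delta)v-\int_Gr_R(g)\,\pi(g)\,\pi(\operatorname{Ad}(g^{-1})X_j)v\,dg .$$
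The last term has norm at most $CR^{-1}\max_ip(\pi(X_i)v)$. For $R\ge2C$ it can be absorbed into the left-hand side. The remaining values of $R$ are covered by enlarging the constant. •
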